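# Approximate String Matching below the Landau–Vishkin Bound

Claude

*Autonomous unpublished manuscript*

## Abstract

We show how to find all occurrences with at most $k$ edits of a pattern of length $m$ in a text of length $u$ in $\tilde O(uk\,(k/m)^{1/3})$ expected time, for every $k\ge\sqrt m$. In this range the $O(uk)$ bound of Landau and Vishkin from 1986 has been the state of the art, up to logarithmic factors. The algorithm is exact and combinatorial. It also gives a faster search of Ziv-Lempel compressed texts in sublinear space.

## 1 Introduction

Bille, Fagerberg, and Gørtz [2] showed that approximate search in a Ziv-Lempel compressed text reduces, in small space, to a constant number of short uncompressed searches per phrase. Their running time is governed by the classical problem on a text about twice as long as the pattern. This paper improves the complexity of that problem.

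### 1.1 Approximate String Matching

The input is a pattern $P$ of length $m$, a text $Q$ of length $u\ge m$, and a threshold $k\le m$. A *match* is a position of $Q$ at which some substring within edit distance $k$ of $P$ ends.

Sellers [13] found all matches in $O(um)$ time, and Landau and Vishkin [12] in $O(uk)$ time. Later work gave bounds of the form $\tilde O(u+k^c u/m)$. Cole and Hariharan [7] obtained $c=4$, Charalampopoulos, Kociumaka, and Wellnitz [5] obtained $c=3.5$, and Kociumaka [10] recently obtained $c=3$. None of these improves on $O(uk)$ when $k\ge\sqrt m$. Kociumaka asks what happens for $m^{1/3+\varepsilon}\le k\le m^{1-\varepsilon}$. We prove the following.

**Theorem 1.** *For $\sqrt m\le k\le m$, all matches and their edit distances can be found in $\tilde O(uk^{4/3}/m^{1/3})$ expected time.*

We use the word RAM, and $\tilde O$ hides factors polylogarithmic in $m$. Randomness affects only the running time.

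At $k=\sqrt m$ the bounds of [12] and [10] both amount to $k^3$ per $m$ letters of text, while Theorem 1 gives $k^{8/3}$. For smaller $k$ we can use the threshold $\lceil\sqrt m\,\rceil$ and spend $\tilde O(um^{1/3})$ time. The improvement is therefore polynomial whenever $m^{4/9+\varepsilon}\le k\le m^{1-\varepsilon}$. We obtain no improvement for $k\le m^{4/9}$.

### 1.2 Compressed Texts

Suppose the problem with text length $2m+2k$ takes time $t$ and space $s$. By [2, Theorem 1], a ZL78 text with $n$ phrases can then be searched in $O(n(\tau+m+t)+occ)$ expected time and $O(n/\tau+m+s+occ)$ space, for any $\tau\ge1$. Here $occ$ is the number of matches. We insert Theorem 1, restarting any run that exceeds twice its expected time bound.

**Theorem 2.** *For $\sqrt m\le k<m$ and $\tau\ge1$, all matches in a ZL78 text with $n$ phrases can be found in $O(n\tau+occ)+\tilde O(nm^{2/3}k^{4/3})$ expected time and $O(n/\tau+occ)+\tilde O(m^{2/3}k^{4/3})$ space.*

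This replaces the term $nmk$ in [2], at the price of more space independent of $n$. If space is unrestricted, Tiskin's $\tilde O(nm+occ)$ time algorithm [14] remains faster.

### 1.3 Techniques

Let $z\approx(m/k)^{1/3}$. We divide the dynamic programming table into $\tilde O(k^2)$ rectangles with precomputed internal distances, and pass only local minima between them. The table, suitably capped, increases by $O(mk)$ in total along its diagonals. We show that all but about $z^2$ minima per rectangle can each be charged $z$ units of this increase. This gives the bound $mk/z+k^2z^2$.

The charging fails where both strings are close to having a period of length at most $z$. There we use a simplified graph whose distances have a closed form, and consult the true distances only at a small set of vertices.

Several ingredients come from earlier work:

- Reusing distance tables of repeated substrings goes back to [8], and we compute the tables by Tiskin's methods [14, 15].
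- Sparse representations of distances appear in [6, 9], and Voronoi diagrams of alignment graphs in [3].
- The link between many occurrences and compressibility is used in [11].
- Our highways are variants of the rails of [10], and counting only deletions is an idea from [16].
- We use the structure theorem of [4] as a black box.

## 2 The Alignment Graph

Throughout, $C$ is a sufficiently large constant. We may assume $k\le m/C$, since otherwise [12] suffices. By covering $Q$ with overlapping substrings, it is enough to treat a text $T$ of length at most $3m/2$. Put
$$z=\lceil(m/k)^{1/3}\rceil,\qquad K=k^2z^2=\Theta(mk/z).$$
Note that $z^3=O(k)$. Our goal is $\tilde O(K)$ expected time.

### 2.1 Selecting a Base

**Lemma 1.** *In $\tilde O(K)$ expected time we can either solve the problem, or reduce it to the case where $P$ and $T$ are concatenations of $O(k)$ substrings, called* phrases, *of a string $B$ of length $\tilde O(kz)$.*

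*Proof.* Group the ending positions $j$ by $g=\lfloor(j-m)/k\rfloor$. A match in group $g$ only aligns $P[i]$ with $T[i']$ for $(g-1)k\le i'-i\le(g+2)k$. If the group has a match, then $P$ splits into at most $8k$ factors, each a letter or a string occurring in $T$ at such an offset. The same holds for $T[gk+1,gk+m]$, truncated to $T$, with occurrences in $P$. Say that the group *passes* if both factorizations exist.

Greedy factorization is optimal. Each factor is found by range predecessor and successor queries in a suffix array. Thus all groups are tested in $\tilde O(m)$ time.

We solve the first $z^2$ and the last $z^2$ passing groups by [12], in $O(k^2)$ time each. If others remain, we trim $T$ to the part that they need.

Cut both strings into blocks of length $k$. There are $O(k)$ blocks, and each is covered by the factorizations of at least $z^2$ solved groups. For each block take the average number of factors meeting it in these factorizations. These averages sum to $O(k)$. For each block, at least $z^2/2$ of the groups use at most twice the average. They copy the block from the $4k$-neighborhoods of $\Omega(z^2)$ different blocks of the other string.

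Sample each block of the untrimmed strings with probability $\min(1,C\log m/z^2)$, and concatenate the $4k$-neighborhoods of the sampled blocks into $B$. With constant probability, $|B|=\tilde O(kz)$ and every block has one of its good neighborhoods in $B$. Greedy parsing with the suffix tree of $B$ then gives $O(k)$ substrings and letters. We repeat until this happens, and append the letters to $B$. ∎

### 2.2 Distances and Descriptions

Insert the same new letter before every letter of $P$, $T$, and $B$. The insertion-deletion distance of two transformed strings is twice their original edit distance [14]. From now on all notation refers to the transformed instance, so $k$ is even. Pad $T$ on both sides with a letter not in $P$.

The *alignment graph* has a vertex $v=(i,j)$ in *row* $i$, *column* $j$, and *diagonal* $d(v)=j-i$. It has *down* edges to $(i+1,j)$ and *right* edges to $(i,j+1)$ of length 1. It has an edge of length 0 to $(i+1,j+1)$ if $P[i+1]=T[j+1]$.

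We write $\mathrm{dist}$ for the undirected distance and $a\le v$ for the coordinatewise order. We use two standard facts. If $a\le v$, some shortest path is monotone. If $a$ and $v$ are incomparable, then $\mathrm{dist}(a,v)=|d(a)-d(v)|$.

Let $D(v)$ be the minimum of $(j\bmod2)+\mathrm{dist}((0,j),v)$ over $(0,j)\le v$. We need the values $D(m,j)\le k$ for even $j$. Call the multiples of $k$ the *cap diagonals*. Let $c(v)$ be $k+2$ plus the distance from $d(v)$ to the nearest cap diagonal. We compute
$$V=\min(D,c).$$
For $i<0$ put $V(i,j)=(j-i)\bmod2$. The function $V$ has the following properties.

- **(V1)** Horizontal and vertical neighbors differ by exactly 1, and $|V(a)-V(v)|\le\mathrm{dist}(a,v)$.
- **(V2)** $V$ is nondecreasing along diagonals, and $0\le V\le2k$.
- **(V3)** Every vertex $v$ has a *predecessor*. This is either an upper or left neighbor of value $V(v)-1$, or the vertex $v-(1,1)$ of value $V(v)$. In the latter case, if $v$ is below row 0, the two are joined by an edge or lie on a cap diagonal.

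The first two are inherited from $D$ and $c$, which have the same parity. For (V3), suppose both neighbors are larger than $V(v)$. Then $V(v-(1,1))=V(v)$ by (V1) and (V2). If the edge is missing, then $D(v)\ge V(v)+2$, so $V(v)=c(v)$ and $c$ has a local minimum at $d(v)$.

We fix one predecessor for each vertex. Two predecessor paths merge if they meet.

The *entry* of a rectangle consists of its left and top sides, and the *exit* of its bottom and right sides. We order a side, entry, or exit by diagonals. Each step is then an *ascent* or a *descent* of $V$, and a *valley* is a vertex between a descent and a following ascent.

The *description* lists the valleys and the two ends, with their values. Each vertex $v$ is *dominated* by a listed vertex $a$, meaning that $V(v)=V(a)+|d(a)-d(v)|$. If we can evaluate $V$, binary search finds the next valley in $\tilde O(1)$ evaluations. For $v$ in the rectangle,
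$$V(v)=\min\{c(v),\ \min_a\,(V(a)+\mathrm{dist}(a,v))\},\tag{1}$$
where $a$ ranges over the description of the entry.

An *oracle* for a rectangle returns entry-to-exit distances in $\tilde O(1)$ time. Tiskin [14, 15] showed that oracles for two rectangles sharing a whole side can be combined into an oracle for their union, in time near-linear in the perimeter.

**Lemma 2.** *Let $A$ be a set of entry vertices and $W(v)=\min_{a\in A}(V(a)+\mathrm{dist}(a,v))$. Suppose distances from the entry to the exit, and to certain listed rows and columns, are available in $\tilde O(1)$ time. After $\tilde O(|A|)$ preprocessing time, $W$ can be evaluated on the exit and on these lines in $\tilde O(1)$ time.*

*Proof.* The *owner* of $v$ is the first $a$ attaining the minimum. By planarity, the owned parts of the exit are intervals in the order of $A$. The usual stack algorithm finds them with $O(|A|)$ binary searches.

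The same holds for the *frontier* of a listed row, which is the row together with the part of the left side below it. Ownership is preserved along shortest paths from the owner. So a site owning part of one frontier owns part of every earlier one.

Compute the owners on the middle frontier and call them *survivors*. On an earlier frontier all survivors own nonempty intervals, so the best survivor is found by a binary search comparing consecutive survivors. Recurse on the earlier rows with the other sites, and on the later rows with the survivors. Each site and each query enters only one branch. Columns are symmetric. ∎

### 2.3 Cells

Choose $r$ and $r'$ independently and uniformly modulo the least power of two exceeding $|P|+|T|+|B|$. An interval of $P$ or $T$ is *dyadic* if its length $s$ is a power of two and its ends are congruent to $r$ modulo $s$. A *piece* is a maximal dyadic interval inside a phrase. There are $\tilde O(k)$ pieces.

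For a power of two $s$, the *cuts of level $s$* are the ends of the string and

1. the positions congruent to $r$ modulo $s$ that are not interior to a piece;
2. the positions in a piece, at distance at least $s$ from its ends, whose position in $B$ is congruent to $r'$ modulo $s$.

The resulting partitions are nested. Their intervals have length between $s$ and $2s$, except for shorter ones at the ends of the string.

An interval is *plain* if $s=1$ or both its ends are cuts of the second kind. Otherwise it is *special*. Each level has $\tilde O(k)$ special intervals, and each plain interval equals one of at most $|B|/s$ aligned blocks of $B$.

A *cell* of level $s$ is a rectangle $I\times J$, where $I$ and $J$ are level $s$ intervals of $P$ and $T$. We start with the $O(1)$ cells of the top level. A cell is a *leaf* if $I$ or $J$ is plain. Otherwise it splits into $O(1)$ cells of level $s/2$. We consider only cells obtained in this way.

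**Lemma 3.** *Oracles for all leaves can be built in $\tilde O(K)$ time.*

*Proof.* At level $s$, build an oracle for each aligned block of $B$ against each special interval and each aligned block. Each is a combination of $O(1)$ oracles of level $s/2$. The time per level is $\tilde O((k+|B|/s)\cdot(|B|/s)\cdot s)=\tilde O(K)$. ∎

For a cell of level $s$, let $\Delta$ be the sum of $V(v+(1,1))-V(v)$ over the vertices $v$ of the table within $30s$ rows and columns of it. Its *budget* is
$$(\Delta+s)/z+z^2.$$
By (V2), the values $\Delta$ of one level sum to $O(mk)$. A level has $\tilde O(\min(k^2,(m/s)^2))$ cells, so the values $s$ sum to $\tilde O(mk)$. Hence all budgets sum to $\tilde O(K)$.

## 3 Approximate String Matching

### 3.1 Searching for Matches

A *root* is a primitive string $R$ that is least among its rotations. We write $x=|R|$ and call the substrings of $R^\infty$ *pure*. A string is *close to $R$* if it is within $12z$ edits of a pure string. A cell of level $s$ is close to $R$ if both its intervals, extended by $5s$ on each side, are close to $R$.

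A cell is *large* if $s\ge Cz^2$, and *inner* if it is at least $30s$ away from the border of the table. It is *tame* if it is large, inner, and close to a root of length at most $z$.

To test an extended interval, cut it into fragments of length $2z$. The only possible root is that of the majority of the fragments. It is verified in $O(sz)$ time by dynamic programming with positions in $R^\infty$ taken modulo $x$.

The algorithm maps the description of the entry of a cell to that of its exit, using the first rule that applies.

1. A tame cell is handled as in Section 4.
2. A leaf is handled by (1) and Lemma 2, in time near-linear in the two descriptions.
3. Otherwise we process the children row by row, splitting and joining descriptions.

The description of the last row gives all matches.

### 3.2 The Size of Descriptions

Let $S$ be a horizontal or vertical segment in an inner cell of level $s$. Shift the line through $S$ by $(-L,-L)$ and by $(L,L)$, where $L\le20s$. Let $f^-\le f\le f^+$ be the values of $V$ on the three lines, indexed by diagonal, and let $\iota=f^+-f^-$. Over the diagonals within $s$ of $S$, the values $\iota$ sum to at most $\Delta$.

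The *path of $d$* is the predecessor path from diagonal $d$ of the last line, up to its first vertex on the first line. Let that vertex have diagonal $d-\delta(d)$. Since these paths do not cross,
$$\delta(d+1)\le\delta(d)+1.$$
The path of $d$ has at most $\iota(d)+|\delta(d)|$ unit edges.

If $\delta(d)\ge y\ge0$, then $f^+(d)\ge f^-(d-y)+y$. The number of descents of $f$ between $d-y$ and $d$ is therefore
$$\tfrac12\,(y+f(d-y)-f(d))\le\tfrac12\,(\iota(d-y)+\iota(d)).\tag{2}$$
If $\delta(d)\le-y$, the symmetric bound holds for the ascents between $d$ and $d+y$.

**Lemma 4.** *Let $1\le h\le b\le s/10$, let $g\in\{1,h\}$, and put $y=\lceil b/g\rceil$. Let $\nu$ be the number of diagonals $d$ within $3b$ of $S$ that are* near, *meaning $-3b\le\delta(d)<y$. Let $M$ be a set of valleys of $S$ in which consecutive elements are separated by at least $h$ diagonals and at least $g$ descents. Then*
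$$|M|=O\big((\Delta+|S|)/b+(\nu+b)/h\big).$$

*Proof.* Cut $S$ into ranges of $b$ diagonals. We classify a range by the values of $\delta$ on it and on its two neighbors.

*Case 1: $\delta\le-b$ throughout.* The ascent after each valley is counted by $b$ instances of the symmetric form of (2). These ranges contain $O(\Delta/b)$ valleys.

*Case 2: $\delta\ge-3b$ throughout.* Give each element of $M$, except the first in each range, the last $g$ descents before it. Each such descent lies between $d-y$ and $d$ for $y$ values of $d$. If $d$ is not near, (2) bounds the descents it counts. A near $d$ counts $O(yg/h)$ of the assigned descents, for either value of $g$. Dividing by $gy\ge b$ gives $O((\Delta+|S|)/b+\nu/h+1)$ elements.

*Case 3: $\delta$ takes a value below $-3b$ and a value above $-b$.* Take two such ranges with disjoint neighborhoods. From the low value of the first to the high value of the second, $\delta$ rises by at most 1 per step, so it passes at least $2b$ near diagonals. Thus there are $O(1+\nu/b)$ such ranges, each with $O(b/h)$ elements. ∎

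Defects just before a line can create a valley in every period. We measure this as follows. Suppose the part of $P$ within $5s$ of position $i$ is close to a root of length $x\le s/(16z)$. This root is unique by the periodicity lemma. Let $e(i)$ be the least number of edits that makes the part within $\min(10^5xz,4s)$ of $i$ pure, and put
$$\beta_s(i)=e(i)\,s/x.$$
If there is no such root, put $\beta_s(i)=0$. The definition for $T$ is the same.

Among $s$ consecutive positions, those with a root have the same root, and one sequence of $12z$ edits bounds all their values $e(i)$. Each edit is counted $O(xz)$ times. Hence
$$\text{the average of }\beta_s\text{ over any }s\text{ consecutive positions is }O(z^2).\tag{3}$$

**Lemma 5.** *Let a large inner cell be close to a root of length $x\le s/(16z)$. On a row or column $i$ of the cell, any $t$ ranges of $x$ diagonals contain $O(t+\mathrm{budget}+\beta_s(i))$ valleys.*

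*Proof.* Consider a row, and trace each valley back $60xz\le4s$ rows. We first discard three kinds of valleys.

- *The path starts at least $z$ diagonals away.* Say it starts to the left. For a diagonal $d'$, let $d$ be the last such valley in $(d',d'+z]$. As in (2), the increase of $V$ on $d'$ is at least twice the number of descents between $d'$ and $d$. Summing over $d'$ shows that there are $O(\Delta/z)$ such valleys.
- *$V$ increases by at least $z$ on the valley's diagonal.* There are $O(\Delta/z)$ of these.
- *The valley is within $2z$ of a cap diagonal.* There are $O(z+zs/k)=O(z+s/z)$ of these.

For a remaining valley $v$, the path is an alignment of cost at most $2z$. Fix an alignment with $R^\infty$ that realizes $e(i)$, and one with at most $12z$ edits for the extended interval of $T$. Let $e$ be $e(i)$ plus the number of edits of the latter within $100xz$ columns of the range of $v$.

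The path and the two alignments have at most $26z$ edits. So the path has $x$ consecutive zero edges that avoid all of them. Since $R$ is primitive, at a vertex $w$ of this stretch the two alignments are at the same position modulo $x$.

Follow both alignments from $w$ to row $i$. This gives a path of length $O(e)$ to a vertex $v'$ where they again agree modulo $x$. Therefore
$$V(v)\ge V(w)+|d(v)-d(w)|\ge V(v')+|d(v)-d(v')|-O(e).$$
So only $O(e)$ valleys lie between $v'$ and $v$. Fixing one column per position of $R^\infty$, a range contains $O(1+e/x)$ possible vertices $v'$. It therefore contains $O(\min\{x,(1+e)(1+e/x)\})=O(1+e)$ remaining valleys.

We may take the ranges to be disjoint. The terms $e(i)$ then sum to $O(\beta_s(i))$, and each edit of $T$ is counted by $O(z)$ ranges. ∎

We use the following theorem of [4]. Let $P'$ be a pattern, $T'$ a text of length $O(|P'|)$, and $1\le\kappa\le|P'|$. Then either $O(\kappa)$ intervals of length $\kappa$ cover the starts of all occurrences with at most $\kappa$ edits, or $P'$ is within $2\kappa$ edits of a substring of $R^\infty$ for a primitive $R$ with $|R|\le|P'|/(128\kappa)$.

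**Lemma 6.** *Each row or column $i$ of an inner cell that is not tame has $O(\mathrm{budget}+\beta_s(i))$ valleys.*

*Proof.* We may assume that the cell is large. Apply Lemma 4 with $L=20s$, $b=z$, and $h=g=1$. It remains to bound $\nu$.

The budget covers the diagonals with $\iota>z$ and those within $4z$ of a cap diagonal. The path of any other near diagonal is an alignment of cost at most $4z$. It contains an occurrence of $I$ extended by $15s$ on each side.

By the theorem, either there are $O(z^2)$ such diagonals, or one exists and this extension is within $8z$ edits of a pure string with $x\le s/(16z)$. In the second case the path shows that the cell is close to this root. Since the cell is not tame, $x>z$. Lemma 5 with $t=O(s/x)$ gives the bound. ∎

### 3.3 Analysis

Section 4 proves the following lemma.

**Lemma 7.** *Apart from $\tilde O(K)$ preprocessing time in total, a tame cell is processed in time near-linear in the sum of the sizes of its two descriptions, its budget, the budgets of its leaves, and the values $\beta$ of the sides of its leaves, each taken at the level of the leaf.*

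Cells that are not inner have total perimeter $O(m)$ per level. All other descriptions used in Section 3.1 are bounded by Lemma 6, applied to the parent cell. The budgets sum to $\tilde O(K)$, so only the terms $\beta_s(i)$ remain.

Each such $i$ is a cut of level $s/2$ within $O(s)$ of a special interval of level $s$ or $2s$. It is thus within $O(s)$ of a position $p\equiv r\pmod{s'}$ that lies within $2s'$ of a phrase boundary, for some power of two $s'\ge s$.

Fix the phrase boundary and $s'$. Cuts of the first kind lie at $O(1)$ fixed offsets from $p$, and $p$ is uniform modulo $s'$. Given $r$, any position is a cut of the second kind with probability $O(1/s)$. By (3), both kinds contribute $O(z^2)$ in expectation.

The expected sum over all phrase boundaries and levels is therefore $\tilde O(kz^2)$. Each line is used by $\tilde O(k)$ cells, so the total is $\tilde O(K)$. This proves Theorem 1.

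## 4 Tame Cells

Fix a tame cell $I\times J$ with root $R$ and $\Lambda$ leaves. Put
$$\theta=100x^2,\qquad N=C\lceil\Lambda z/x\rceil.$$

### 4.1 Tiles and Highways

An *impurity* is a substring of length $x+1$ that is not pure. A *patch* is a maximal interval of positions within $40\theta$ of an impurity. Patches have total length $O(z\theta)$. Cut each patch contained in $I$ or $J$ into blocks of length $\theta$, starting at its left end. A *window* consists of two consecutive blocks.

A window of $P$ is *right-cheap* if it arises from a pure string by at most $x/1000$ deletions. A window of $T$ is right-cheap if it arises from a pure string by at most $x/1000$ insertions. Exchanging insertions and deletions defines *down-cheap*. Let $N_r$ and $N_d$ count the windows that are not right-cheap and not down-cheap, respectively. There are three modes.

- **Explicit:** $N_r,N_d>N$. We simply continue with rules 2 and 3 of Section 3.1.
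- **One-sided:** $N_r\le N<N_d$, or the transposed case, which is symmetric. Here *cheap* means right-cheap.
- **Two-sided:** $N_r,N_d\le N$. Here *cheap* means pure.

Until Section 4.5 we consider the last two modes.

In both modes only $O(N)$ windows are not cheap. To see this in the two-sided mode, take a window that is both right-cheap and down-cheap. Within $\theta/4$ of each end it has a copy of $R$ untouched by either sequence of edits. The distance between these copies is congruent to both $-e_1$ and $e_2$ modulo $x$, where $e_1,e_2\le x/1000$ count the edits between them. Hence $e_1=e_2=0$, and the middle of the window is pure.

The edits of a cheap window divide it into *tiles*, one for each copy of $R$. Two overlapping cheap windows share an untouched copy of $R$, where we switch from one division to the other. Outside patches the tiles are the copies of $R$. The tiles have the following properties.

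- A tile of $P$ is a subsequence of $R$, and $R$ is a subsequence of every tile of $T$.
- Within $10\theta$ consecutive letters, the tile lengths deviate from $x$ by at most $x/50$ in total.
- Tiles farther than $3\theta$ from all impurities equal $R$, by the congruence argument above.

Extend each window that is not cheap by $10\theta$ on both sides, merge extensions less than $\theta$ apart, and round to tile boundaries. The resulting intervals are the *clusters*. The tiling reaches at least $8\theta$ into each end of a cluster. The *segments* are the clusters and the tiles outside them. A patch that sticks out of $I$ or $J$, rounded to tile boundaries, is one additional segment.

A *joint* is a vertex whose row and column are tile boundaries. A *node* is a vertex whose row and column are segment boundaries. From each joint, fix a path without down edges across the next tile of both strings. These paths concatenate to *highways*. Where both strings are pure, highways are diagonals spaced $x$ apart.

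**Lemma 8.** *In a tiled area, a monotone path that spans $\theta$ rows or $\theta$ columns and meets no highway has at least $x/4$ down edges in its first $2\theta$ rows. If the area is pure, the path is not a shortest path.*

*Proof.* The path stays between two neighboring highways, so its diagonal varies by at most $1.1x$. Suppose it has fewer than $3x$ unit edges. Then it has $2x$ consecutive zero edges within tiles equal to $R$. By primitivity it passes through a joint, a contradiction. So it has at least $3x$ unit edges, of which at least $0.9x$ go down. In a pure area, a detour along a highway costs at most $2x$. ∎

A vertex is *clean* if neither string has an impurity within $50\theta$ of it. By Lemma 8, around a clean vertex $V$ is the minimum of $c$ and the values obtained by moving straight from the two neighboring highways. Hence $V$ depends only on the diagonal there. There are $O(1)$ valleys per $x$ diagonals, and every valley with $V<c$ lies on a highway.

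For a clean highway vertex $v$, let $v^-\le v\le v^+$ be the nearest nodes on its highway. All three have the same value.

### 4.2 A Simplified Graph

For a segment $X$, give its $r$th position the value
$$\mathrm{lcs}(X,R^r)-\mathrm{lcs}(X,R^{r-1})\in[0,x],$$
where lcs is the length of a longest common subsequence. Patches that stick out get the values 0.

These values are nonincreasing in $r$. Indeed, an alignment of $X$ with $R^{r+1}$ crosses an alignment with its middle $R^{r-1}$, and exchanging tails gives two alignments with $R^r$. The values are thus determined by $\max_r(\mathrm{lcs}(X,R^r)-\lambda r)$ for $\lambda=0,\dots,x$. Dynamic programming modulo $x$ gives each maximum in $O(|X|x)$ time.

Let $\alpha_i$ and $\alpha'_j$ be the values in $P$ and $T$. The directed grid $\Gamma$ has right and down edges of gain 0, and a diagonal edge of gain $\alpha_i+\alpha'_j-x$ into every $(i,j)$. Let $G(a,v)$ be the maximum gain of a path from $a$ to $v$, or 0 if $a\not\le v$. Put
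$$\ell(a,v)=\|a-v\|_1-2G(a,v).$$
The function $\ell$ is subadditive along increasing sequences of vertices.

**Lemma 9.** *Let $a$ and $v$ be nodes.*

1. *We have $\mathrm{dist}(a,v)\le\ell(a,v)$. More precisely, an optimal path in $\Gamma$ with diagonal edges $e_1,\dots,e_r$ yields an increasing chain of rectangles $X_t\times Y_t$, each inside the two segments of $e_t$. Crossing these optimally and joining them by arbitrary monotone paths gives length at most $\ell(a,v)$.*
2. *Equality holds if $a$ and $v$ span a straight line, one tile of each string, or a cluster against tiles equal to $R$.*
3. *Moving $v$ to another node in its row or column changes $\ell(a,v)$ by at most the distance moved.*

*Proof.* (1) If a segment $X$ is used by $q$ edges, their values sum to at most $\mathrm{lcs}(X,R^q)$. Split $X$ into $q$ parts according to an optimal alignment with $R^q$. Do this in both strings, and sum the inequalities
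$$\mathrm{lcs}(X_t,Y_t)\ge\mathrm{lcs}(X_t,R)+\mathrm{lcs}(R,Y_t)-x.$$

(2) For two tiles, pair their first positions. For a cluster, pair its initial positions with the first positions of the tiles.

(3) Adding a segment $Y$ raises $G$ by at least 0 and at most the sum of its values, which is at most $|Y|$. ∎

**Lemma 10.** *We can maintain a set of weighted vertices of $\Gamma$, called* sources, *under insertions in $\tilde O(1)$ amortized time. For any $v$, we can find in $\tilde O(1)$ time the source $\sigma\le v$ minimizing $\mathrm{weight}(\sigma)+\ell(\sigma,v)$, and also the minimum $F(v)$ of this expression over all sources.*

*Proof.* An optimal path with $r$ diagonal edges pairs, in order of position, the $r$ largest row values with the $r$ largest column values. Subtract a tiny multiple of $i+j$ from every diagonal gain. The optimal set of diagonal edges is then unique, and each has positive original gain. Join them by going first down and then right.

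Subpaths of these *canonical paths* are canonical. Range counting and range sum structures on the two value sequences, with binary search, give the gain of a canonical path, its $t$th diagonal edge, and its position in any row in $\tilde O(1)$ time.

Let the *owner* of $v$ be its best source $\sigma\le v$, with ties broken by a fixed order. All vertices on the canonical path from the owner have that same owner. Hence these paths form a forest.

*One row.* Consider two sources, with $\sigma'$ not above $\sigma$. If $\sigma$ owns $v$ and its path passes left of $\sigma'$, then $\sigma'$ owns nothing to the left of $v$ in that row. The same holds for the right. So $\sigma'$ owns an interval of the row, which binary search finds. Consequently $q$ sources divide a row below them into $O(q)$ intervals, forming a Davenport–Schinzel sequence of order 2. Divide and conquer computes these in $\tilde O(q)$ time.

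*All rows below a set of sources.* Let $i_0$ be the row of the lowest source, and call its intervals *arcs*. The arc of a lower vertex is the arc from which its path leaves row $i_0$. We recurse on a range of rows and a set of arcs.

Compute the division of the middle row among the sources of these arcs. An arc *survives* if some vertex of that row is owned by the arc's source and is reached through the arc. Binary search finds such a vertex if one exists, and we store its path as a *witness*.

The arc of a query below the middle row must survive. For a query on or above it, the witnesses of other arcs are disjoint from the query's path below row $i_0$. Thus, if the query's arc survives, binary search among the witnesses narrows it down to two candidates. Pass the survivors to the lower half and the other arcs to the upper half. This takes $\tilde O(q)$ time in total, and a query follows one branch.

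*Arbitrary queries.* A balanced tree over the sources, sorted by row, reduces a query to $O(\log m)$ such sets. The logarithmic method [1] supports insertions. For $F$ we also take the minimum of $\mathrm{weight}(\sigma)+\|\sigma-v\|_1$, using range trees. ∎

### 4.3 Searching for Shortest Paths

A leaf is *regular* if it is large, $P$ has no impurity within $100\theta$ of its top and bottom rows, and $T$ has none within $100\theta$ of its left and right columns. Every patch that meets an interval of a regular leaf lies inside that interval.

Fix a regular leaf. A boundary vertex is *exposed* if it is within $100\theta$ of a corner or of an impurity of either string. In the one-sided mode, a boundary vertex that is not exposed is *heavy* if there are at least $x/4$ descents among the $4x$ steps before it, or among the $4x$ steps after it. In the two-sided mode no vertex is heavy.

Let $i^*$ be the last tile boundary at least $10\theta$ above the bottom side. Define the column $j^*$ likewise for the right side.

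For a cluster $X$, extend it by $4\theta$ on both sides and remove the letters not in $R$. Let $r_X$ be the least number such that the result is a subsequence of $R^{r_X}$. A node of the leaf is a *forward portal* in the following cases and their transposes.

- It is on the first row of a cluster $X$ of $P$, within $(r_X+1)x+100\theta$ columns of an impurity of $T$ or of a vertical side.
- It is on row $i^*$, within $100\theta$ columns of an impurity of $T$ or of a vertical side.

Rotating these definitions by $180^\circ$ gives the *backward portals*.

**Lemma 11.** *Let $a$ be an entry vertex on a highway that is not exposed. Let $v\ge a$ be an exit vertex with $V(v)=V(a)+\mathrm{dist}(a,v)$. Assume that $v$ is on a highway if it is clean and not a corner. Then one of the following holds.*

1. *A forward portal $p\ge a^+$ satisfies $V(p)=V(a)+\ell(a^+,p)$ and $V(v)=V(p)+\mathrm{dist}(p,v)$.*
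2. *The vertex $v$ is a clean highway vertex, and $V(v)=V(a)+\ell(a^+,v^+)$.*
3. *The vertex $a$ is heavy.*

*The statement rotated by $180^\circ$, with $V$ replaced by $-V$, also holds.*

*Proof.* If $v$ is a clean highway vertex, replace it by $v^+$. We walk from $a^+$ so that the length walked plus the remaining distance to $v$ stays equal to $\mathrm{dist}(a,v)$. The walk will consist of parts covered by Lemma 9(2). So if it reaches a forward portal, (1) holds and we stop.

In the one-sided mode, the walk is *stuck* at $w$ if a shortest monotone path from $w$ to $v$ has at least $x/4$ down edges in its first $2\theta$ rows. Rules (c) and (d) stop when the walk is stuck. We use the first applicable rule below, where (a)–(c) include their transposes.

**(a) At a node on row $i^*$.** If $v$ is within $20\theta$ columns, then $v$ is clean and not a corner, so it is now a node. The remaining strings are powers of $R$, and (2) holds. Otherwise move one tile right. This loses nothing, since the rest of $P$ is pure and still fits into the pure part of $T$ ahead.

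**(b) On a tile boundary row that is not above $v$.** Move right to column $j^*$. This rule keeps the walk from passing $v$ by more than a tile, and from passing it at all if $v$ is a node.

**(c) At a node on the first row of a cluster $X$.** Let $\pi$ be a shortest monotone path to $v$. The node is not a portal, so $T$ is pure far ahead.

Suppose $\pi$ advances $(r_X+1)x$ columns before reaching the row $4\theta$ below $X$. By the definition of $r_X$, one copy of $R$ is then superfluous, and we move one tile right.

Otherwise $\pi$ reaches that row within the pure columns. Follow $\pi$ until $2\theta$ rows before the end of $X$. By Lemma 8, either the walk is stuck there or $\pi$ meets a highway within $\theta$ more rows. From that highway continue by (d), subject to (b), until we reach a node on the last row of $X$.

**(d) At a vertex $w$ of a highway $H$.** Follow $H$ to its next joint. In the two-sided mode this uses only zero edges.

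In the one-sided mode, first suppose $v$ is fewer than $2\theta$ rows below $w$. Then $v$ is far to the right. We can follow $H$ and go on to $v$ without ever decreasing the diagonal, which is optimal.

Otherwise, since the walk is not stuck, a shortest path $\pi$ cannot reach the highway left of $H$ within $2\theta$ rows. By Lemma 8, some vertex of $\pi$ in the second $\theta$ rows is on or to the right of $H$. Following $H$ and then moving right reaches this vertex without down edges, which is optimal.

It remains to show that $a$ is heavy if the walk gets stuck at some $w$. Put $U=(V-d)/2$. This function does not increase along right edges, zero edges, or upward steps. It increases by at most 1 along a down edge. On the walk, and on shortest monotone paths from it to $v$, its increase is exactly the number of down edges.

Start a second walk at the node $a^\circ=a^+-(0,4x)$, and keep it four highways to the left of the first. During (d) it follows its own highway. At a cluster of $P$ it copies the first walk $4x$ columns to the left. At a cluster of $T$ it copies it $4x$ rows lower. These copies exist because the other string is pure there.

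To change between the two positions, the second walk advances four tiles, or waits while the first advances four tiles. Waiting is possible, since $P$ is pure for many periods after a cluster of $T$ has been crossed.

The second walk thus reaches a vertex $w^\circ$ with the same number of down edges. This vertex is within $5x$ of $w$, weakly left of and weakly below it, and $d(w^\circ)\le d(w)-3x$.

Let $w'$ be the end of the $\lceil x/4\rceil$th down edge after $w$ on the path witnessing that the walk is stuck. If $w'$ is not below $w^\circ$, we reach it from $w^\circ$ by moving up and right. Otherwise we move right to a highway at least $x$ diagonals left of $w$, follow it to the row of $w'$, and move right again. In both cases
$$U(w)+x/4\le U(w')\le U(w^\circ)\le U(a^\circ)+U(w)-U(a).$$
The difference $U(a^\circ)-U(a)$ counts the descents among the $4x$ steps before $a$. So $a$ is heavy.

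The argument is unchanged under the rotation. ∎

### 4.4 Computing Descriptions

We process the leaves in the order of the recursion and maintain the sources of Lemma 10. Every source is a node $\sigma$ of weight at least $V(\sigma)$, so $F\ge V$ on nodes. A source lies in an unprocessed leaf only if it is on its entry.

A clean highway vertex $v$ is *served* if some source $\sigma\le v^+$ has $\mathrm{weight}(\sigma)+\ell(\sigma,v^+)=V(v)$. To *record* $v$ is to insert $v^-$ with weight $V(v)$, which serves it. We keep two invariants on the entry of the tame cell and on the exits of all processed leaves.

- $V$ can be evaluated in $\tilde O(1)$ time.
- Every clean local minimum with $V<c$ is served.

Initially we record the clean highway vertices of the given description. For a leaf that is not regular, we list the description of its entry, apply (1), and record the clean highway vertices in the description of its exit.

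A regular leaf is processed in three steps.

**Step 1: Select entry vertices.** We form a subset $A$ of the description of the entry. It contains the two ends, all heavy valleys, and a dominating vertex for each exposed vertex.

In addition, for each forward portal $p$ we find the best source $\sigma\le p$, if there is one. On its canonical path take the last three diagonal edges whose segments are not both contained in the leaf. Consider the top side in the column of $\sigma$ and in the columns of these segments, and the left side in the corresponding rows. Add dominating vertices for all of these. Only $O(1)$ are new, since the rows and columns of clusters are exposed.

Let $W(v)=\min_{a\in A}(V(a)+\mathrm{dist}(a,v))$. We claim that
$$W(p)\le\mathrm{weight}(\sigma)+\ell(\sigma,p).\tag{4}$$
In the chain of Lemma 9(1), take the last rectangle that starts outside the leaf, or $\sigma$ if there is none. The path can be routed to enter the leaf at the top left corner, on the top side in a column of this rectangle, or on the left side in one of its rows.

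A later edge whose segments are not both in the leaf must use a segment straddling the top or left side. These two segments equal $R$, so each is used at most once. Hence the rectangle belongs to one of the three selected edges, and (4) follows.

**Step 2: Evaluate the exit.** Prepare $W$ by Lemma 2. We claim that every exit valley $v$ with $V(v)<c(v)$ is already served or satisfies $W(v)=V(v)$.

Let $a$ attain the minimum in (1). Then $V(a)<c(a)$. Also $a\le v$, since otherwise a neighbor of $v$ on the exit would be closer to $a$. If $a\in A$ we are done. Otherwise $a$ is a served highway vertex that is neither exposed nor heavy, and Lemma 11 applies. In case (2), $v$ is served. In case (1), the best source gives the exact value at $p$. Then $W(p)=V(p)$ by (4), and so $W(v)=V(v)$.

It follows that for every exit vertex $v$,
$$V(v)=\min\{c(v),\ W(v),\ \min_w\,(F(w^+)+|d(w)-d(v)|)\}.$$
Here $w$ ranges over the clean highway vertices nearest to $v$, in each direction and on each of the two sides. Indeed, all terms are upper bounds. If the vertex dominating $v$ has value $c$ or $W$, one of the first two terms is exact. If it is served, the third is exact by Lemma 9(3).

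**Step 3: Insert sources.** Insert each backward portal $p$ with weight $W(p)$. Record the clean highway vertices of $A$. On the exit, record the exposed clean highway vertices and the heavy valleys on highways.

To check the second invariant, let $v$ be a clean exit valley with $V(v)<c(v)$ that is not exposed and was not served. By Step 2, some $a\in A$ gives its value, and again $a\le v$ and $V(a)<c(a)$. Apply the rotated Lemma 11. In case (1), a backward portal has $W(p)=V(p)$ and now serves $v$. In case (2), the source $a^-$ serves $v$. In case (3), $v$ was recorded.

After the last leaf, we list the description of the exit of the tame cell by binary search.

### 4.5 Analysis

Let $\Delta^*$ be the value $\Delta$ of the tame cell.

**Lemma 12.** *Let $M$ be a set of valleys on a side $S$ of a leaf. Suppose that either*

- *the mode is one-sided and consecutive elements are separated by at least $x/4$ descents, or*
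- *the mode is explicit and they are at least $x$ diagonals apart.*

*Then $|M|=O(\Delta^*/(\Lambda z)+|S|/z+z^2)$.*

*Proof.* Let $\varepsilon=10^{-6}$. Apply Lemma 4 in the tame cell, with $L$ equal to four times its level and $b=\lfloor\varepsilon Nx\rfloor$. In the first case use $h=g=\lceil x/4\rceil$. In the second use $h=x$ and $g=1$. Since $N<N_d=O(z)$, we have $b=O(z^2)$, and the lemma applies. It suffices to show
$$\nu=O(\Delta^*/N+b(1+|S|/k)+xz^2).$$

The first term covers the diagonals with $\iota>\varepsilon N$, and the second those within $4b$ of a cap diagonal. The path of any other near diagonal is an alignment that crosses all of $I$ and $J$ and stays in their extensions.

In the first case, this path has at most $5\varepsilon N$ right edges and at most $4\varepsilon Nx$ down edges. In the second case the same holds when $\delta\le0$. The diagonals with $\delta>0$ are handled by the transposed argument, using $N_r>N$.

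Fix $N/2$ disjoint windows that are not down-cheap. The path crosses at least $N/4$ of them with no right edge and at most $x/1000$ down edges. Each of these is aligned with a string that is not pure, as it would otherwise be down-cheap. That string contains one of the $O(z)$ edits separating the other extended interval from a pure string.

A given window and a given edit meet in this way for only $O(\theta+b)$ diagonals. So the number of these diagonals is
$$O(Nz(\theta+b)/N)=O(xz^2).\qquad∎$$

*Proof of Lemma 7.* The terms $\Delta^*/(\Lambda z)$ of Lemma 12 sum to $O(\Delta^*/z)$ over the leaves. Leaves that are not large have perimeter $O(z^2)$. Lemma 5 applies to all other leaves.

*Explicit mode.* Lemma 12 bounds the number of ranges of $x$ diagonals needed to cover the valleys of a side. Lemma 5 then bounds the descriptions.

*Large leaves that are not regular.* Some side $i$ has an impurity nearby, so $s/x\le\beta_s(i)$. Use Lemma 5 with $t=O(s/x)$.

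*Exposed vertices.* These are covered by $O(zx)$ ranges of $x$ diagonals, so Lemma 5 bounds the exposed valleys.

*Heavy valleys.* Scan a side from its first valley, repeatedly skipping $\lceil x/4\rceil$ descents and selecting the next valley. Do this in both directions. Each step is a binary search, and Lemma 12 bounds the number of steps. Every heavy valley is within $4x$ diagonals of a selected valley, and each such neighborhood has $O(1)$ clean valleys.

*Portals.* Clusters have total length $O(\min(N,z)\theta)$ and contain $O(z)$ edits. Hence
$$\sum_X(r_X+x)=O(\min(N,z)\,x+z).$$
A cluster $X$ and a block of a patch of the other string give $O(r_X+x)$ portals, in at most one regular leaf. These total $O(z(Nx+z))=O(\Lambda z^2)$. The portals caused by the sides, and those on $i^*$, $j^*$ and their rotated versions, number $O(zx)$ per leaf.

*Preprocessing of intervals.* For an interval of level $s$ and each mode, the tiles, clusters, values, and range structures take $\tilde O(sz^2)$ time. The total is $\tilde O(mz^2)=\tilde O(K)$.

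*Distances to backward portals.* In a regular leaf of level $s$, these portals lie on $O(z)$ rows and columns. Lemma 2 needs the distances from the entry to those lines.

Split the interval of $P$ into $O(z)$ pure strings and letters, cutting at all required rows. Each pure string is a concatenation of $O(\log m)$ strings that are dyadic fragments of $R$ or powers $R^{2^e}$. There are $\tilde O(x)$ such strings. Combining oracles therefore gives oracles for all required prefixes, against the interval of $T$, in $\tilde O(zs)$ time. Columns are symmetric.

The lines depend only on the mode and on the two strings of the leaf, because all relevant patches lie inside them. So we build these oracles once for each mode and each pair of Lemma 3. Since $s\ge z^2$, the time per level is
$$\tilde O\big((k+|B|/s)\cdot(|B|/s)\cdot zs\big)=\tilde O(K).$$
This proves Lemma 7 and completes the proof of Theorem 1. ∎
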